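\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{array,booktabs}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Qlb}{\overline{\mathbf Q}_\ell}
\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\WW}{\mathbb W}
\newcommand{\GG}{\mathbb G}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
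\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\nil}{^{\circ\circ}}
\newcommand{\an}{^{\mathrm{an}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Frob}{Frob}

\title[A Cohomological Formula for Local Epsilon Factors]
{A Cohomological Formula for Local Epsilon Factors\\ over $p$-adic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11S37, 11S40, 14F20, 14G45}
\keywords{local epsilon factors, local constants, local Fourier transform,
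Fargues--Fontaine curve, nearby cycles, Gauss sums}

\begin{document}
\begin{abstract}
We express the local epsilon factor of an arbitrary Weil representation
of a $p$-adic field as a determinant on a single \'etale cohomology
group. The space is the Frobenius cover of the Fargues--Fontaine curve,
and the coefficients are the given representation twisted by an explicit
Artin--Schreier--Witt sheaf. This is a mixed-characteristic counterpart
of Laumon's formula. It holds for every rank, every ramification and
every $p$.

The construction commutes with induction, and the proof does not assume
that epsilon factors exist. It therefore also gives a local proof of the
existence theorem of Langlands and Deligne, from which Langlands's Main
Lemmas follow together. The method applies in equal characteristic as
well.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{sec:introduction}

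Langlands \cite{Langlands} and Deligne \cite{Deligne} attached an epsilon
factor to every representation of the Weil group of a nonarchimedean
local field. In rank one it is a Gauss sum. In higher rank it is
specified indirectly: one writes the representation as a combination of
induced characters, multiplies the Gauss sums of these characters, and
proves that the choices do not matter. This paper gives, for $p$-adic
fields, a formula in terms of the representation itself.

Let $F$ be a nonarchimedean local field with ring of integers $\cO$,
maximal ideal $\p=\pi\cO$, and residue field $k$ of cardinality $q$ and
characteristic $p$. Fix a prime $\ell\ne p$. A \emph{representation} of
the Weil group $W_F$ is finite-dimensional over $\Qlb$ and trivial on an
open subgroup of the inertia group $I_F$. Complex representations are
included by choosing a field isomorphism $\Qlb\simeq\mathbf C$. The
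reciprocity map sends uniformizers to geometric Frobenius elements.

The \emph{level} $N=N(\psi)$ of a nontrivial additive character $\psi$ of
$F$ is the least integer such that $\psi$ is trivial on $\p^N$. For a
character $\chi$ of $F^\times$, let $a(\chi)=\sw(\chi)+1$ be the least
$a\ge1$ such that $\chi$ is trivial on $1+\p^a$. For a Haar measure $dx$
on $F$, put
\begin{equation}\label{eq:rank-one}
 \eps_0(\chi,\psi,dx)=\int_{\pi^{N-a(\chi)}\cO^\times}\chi(x)^{-1}\psi(x)\,dx.
\end{equation}
The \emph{existence theorem} of Langlands and Deligne says that
\eqref{eq:rank-one} has a unique extension $\eps_0(V,\psi,dx)$ to all
representations which is multiplicative in exact sequences and satisfies
\begin{equation}\label{eq:inductive}
 \eps_0(\Ind_K^FV,\psi)=\eps_0(V,\psi_K),\qquad \psi_K=\psi\circ\Tr_{K/F},
\end{equation}
for $K/F$ finite separable and $V$ virtual of dimension zero. The measure
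plays no role in dimension zero. The usual epsilon factor is
$\eps_0(V,\psi,dx)\det(-\Frob\mid V^{I_F})^{-1}$
\cite[\S\S4--5]{Deligne}.

Suppose now that $F$ is a finite extension of $\Q_p$. Let $C$ be a
completed algebraic closure of $\Omega=k((t))$, and consider the diamond
\[
 Y=\Spd F\times_{\Spd k}\Spd C.
\]
Its quotient by the Frobenius of $C$ is the Fargues--Fontaine curve. A
representation $V$ of $W_F$ defines a local system on $Y$ through the
first factor, and $W_\Omega$ acts on $Y$ through the second. A point of
$Y$ is an ideal $(\xi)$ in a ring of ramified Witt vectors. If $\varphi$
is the Witt vector Frobenius, the equation
\begin{equation}\label{eq:kernel}
 z-\varphi(z)=[t]\log\xi
\end{equation}
defines a torsor over $Y$ under the additive group of $F$, independent of
the generator $\xi$ (Section~\ref{sec:kernel}). Let $\cL_\psi$ be the
local system of rank one obtained from this torsor and $\psi$, and put
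\[
 \Phi_\psi(V)=H^1(Y,V\otimes\cL_\psi).
\]
Let $\tau\in W_\Omega$ correspond to $-t\in\Omega^\times$ under
reciprocity. Finally, put
\[
 \gamma(\psi,dx)=\int_{\p^s}\psi(x^2/2)\,dx\qquad(s\ll0).
\]
For the self-dual measure this is the Weil index of $\psi(x^2/2)$, an
eighth root of unity \cite{Weil}.

\begin{theorem}[Cohomological formula]\label{thm:main}
Let $F$ be a finite extension of $\Q_p$, and put $e=v_F(p)$. Let $V$ be a
representation of $W_F$ that is trivial on the upper ramification group
$W_F^n$, where $n\ge1$ is an integer. Let $\psi$ have level
$N\ge2n+5e+1$.
\begin{enumerate}[label=(\alph*)]
\item One has $H^i(Y,V\otimes\cL_\psi)=0$ for $i\ne1$, and $\Phi_\psi(V)$
is a continuous representation of $W_\Omega$ with
\begin{equation}\label{eq:dimension}
 \dim\Phi_\psi(V)=(N-1)\dim V-\sw(V).
\end{equation}
\item The epsilon factor of $V$ is
\begin{equation}\label{eq:main}
 \eps_0(V,\psi,dx)=\gamma(\psi,dx)^{\dim V}\,
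 \det\bigl(-\tau\mid\Phi_\psi(V)\bigr)^{-1}.
\end{equation}
\item If $V=\Ind_K^FV'$ and $k'$ is the residue field of $K$, then
$\Phi_\psi(V)\simeq\Ind_{k'((t))}^{k((t))}\Phi_{\psi_K}(V')$.
\end{enumerate}
\end{theorem}

The condition on $N$ restricts only the normalization of $\psi$. It is
met by $\psi^b(x)=\psi(bx)$ for a suitable $b\in F^\times$, and
\begin{equation}\label{eq:scaling}
 \eps_0(V,\psi^b,dx)=\det V(b)\,|b|^{-\dim V}\eps_0(V,\psi,dx).
\end{equation}
Thus \eqref{eq:main} computes every local epsilon factor of $F$. The
existence theorem is not assumed; it is established in the course of the
proof. One may therefore take \eqref{eq:main} as the definition.

\subsection{Historical background}
Dwork \cite{Dwork} constructed the local constants up to sign. Langlands
\cite{Langlands} reduced their existence to four identities between Gauss
sums, his Main Lemmas, and Deligne \cite{Deligne} proved existence using
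global functional equations. Ueda \cite{UedaFML,UedaSML} has recently
given complete local proofs of the First and Second Main Lemmas by
explicit calculation. In all these works the epsilon factor of a
representation is obtained from a Brauer decomposition.

In equal characteristic, Laumon \cite[Th\'eor\`eme~3.5.1.1]{Laumon}
expressed the epsilon factor as a determinant on his local Fourier
transform. Guignard \cite{Guignard} gave a cohomological definition using
Gabber--Katz extensions, and proved the induction formula from the
product formula in rank one. See also \cite[\S10]{UedaGL3} for the
determinant of Laumon's transform. These constructions use that $F$ is
the local field of a curve over $k$. Yasuda's theory \cite{Yasuda} allows
mixed characteristic, but it rests on the classical constants.
Ansch\"utz and Le Bras \cite{AL} defined a Fourier transform on
Banach--Colmez spaces; its kernel is different from \eqref{eq:kernel},
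and the rank they compute is related to formal degrees. To our knowledge,
no analogue of Laumon's formula was known for $p$-adic fields.

Several earlier ideas enter the proof. Computing a determinant of
cohomology on a symmetric power is the method of Deligne's 1974 letter to
Serre \cite[Appendix]{BE}. Fargues \cite{Fargues} studied symmetric powers
of $\Spd F/\varphi^{\mathbf Z}$ and described the Lubin--Tate torsor by
primitive elements; Lemmas~\ref{lem:LT} and~\ref{lem:sum-map} are variants
of his results. The simplification of epsilon factors under highly
ramified twists is central in \cite{Deligne,DH}. Their variation in
families was studied in equal characteristic by Takeuchi \cite{Takeuchi}.

\subsection{Structure of the proof}\label{sec:structure}
We use local class field theory, Brauer's theorem, and general theorems
of \'etale cohomology. No global field with completion $F$ is chosen.

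The functor $\Phi_\psi$ commutes with induction because the logarithm
turns norms into traces (Proposition~\ref{prop:induction}). The main work
is therefore the case of a character $\chi$. We deform $\chi^{-1}$ in the
algebraic family of characters
\[
 u\longmapsto\chi(u)^{-1}\psi(-[t]\log u)
\]
of the units of $\cO/\p^N$, regarded as a perfect ring scheme over $k$.
Let $\cN$ be the complex of nearby cycles of this family at $t=0$, and put
$d=N-a(\chi)$. The stalk of $\cN$ at the non-unit $\pi^d$ is computed in
two ways.
\begin{center}
\begin{tabular}{@{}>{\raggedright\arraybackslash}p{0.42\textwidth}>{\raggedright\arraybackslash}p{0.52\textwidth}@{}}
\toprule
Statement & Argument\\
\midrule
$\cN_{\pi^d}$ is the $d$th graded symmetric power of
$H^*(Y,\chi\otimes\cL_\psi)$.
& A Witt vector close to $\pi^d$ factors into $d$ points of $Y$
(Proposition~\ref{prop:symmetric}).\\
\addlinespace
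$\cN_{\pi^d}$ is a line in degree $d$, the quotient of the generic Gauss
sum of the family by that of $\chi$.
& The Fourier transform on $\cO/\p^N$ commutes with nearby cycles
(Proposition~\ref{prop:stalk}).\\
\addlinespace
The value of the generic Gauss sum at $\tau$ does not depend on $\chi$.
& The sum has a single stationary point, $u=[t]$
(Proposition~\ref{prop:stationary}).\\
\bottomrule
\end{tabular}
\end{center}
Together these give the theorem in rank one
(Proposition~\ref{prop:rank-one}). The general case is assembled as
follows.

\begin{proof}[Proof of Theorem~\ref{thm:main} and of the existence theorem for $p$-adic fields]
Part (c) is Proposition~\ref{prop:induction}. Call a pair $(L,\chi)$
\emph{$n$-bounded} if $L/F$ is finite separable, $W_F^n\subset W_L$, and
$\chi$ is a character of $W_L$ trivial on $W_F^n$. For such a pair,
Lemma~\ref{lem:bounds} and the hypothesis on $N$ give
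\[
 N(\psi_L)\ge2a(\chi)+5v_L(p).
\]
Hence Proposition~\ref{prop:rank-one} applies to $\chi$ and $\psi_L$.

There is a finite Galois extension $M/F$ with $W_F^n\subset W_M$ such
that $I_M$ acts trivially on $V$. Then $V|_{I_F}$ is a direct summand of a
sum of copies of $(\Ind_M^F1)|_{I_F}$. The groups
$H^i(Y,V\otimes\cL_\psi)$, with their action of $I_\Omega$, are additive
functors of $V|_{I_F}$. Propositions~\ref{prop:induction}
and~\ref{prop:rank-one}, applied to $(M,1)$, therefore give the vanishing,
finite-dimensionality and continuity in (a). Exact sequences of
representations split over $I_F$, so $\Phi_\psi$ is exact. Thus
$\dim\Phi_\psi(V)$ is additive in $V$, and
$\delta(V)=\det(-\tau\mid\Phi_\psi(V))$ is multiplicative. Both extend to
virtual representations trivial on $W_F^n$.

Take any presentation
\begin{equation}\label{eq:presentation}
 V=(\dim V)\cdot1+\sum_im_i\Ind_{L_i}^F(\chi_i-\chi_i'),\qquad m_i\in\mathbf Z,
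\end{equation}
in which all $(L_i,\chi_i)$ and $(L_i,\chi_i')$ are $n$-bounded. One exists
by Lemma~\ref{lem:Brauer}. If $L/F$ has ramification index $e'$, residue
degree $f'$ and different exponent $D$, then $N(\psi_L)=e'N-D$ and
$\sw(\Ind_L^F\chi)+[L:F]=f'(D+a(\chi))$. For an $n$-bounded pair it
follows that
\[
 \dim\Phi_\psi(\Ind_L^F\chi)=f'\bigl(N(\psi_L)-a(\chi)\bigr)
 =(N-1)[L:F]-\sw(\Ind_L^F\chi).
\]
This proves \eqref{eq:dimension}. The same two propositions give
\begin{equation}\label{eq:assembly}
 \gamma(\psi,dx)^{\dim V}\delta(V)^{-1}
 =\eps_0(1,\psi,dx)^{\dim V}
 \prod_i\left(\frac{\eps_0(\chi_i,\psi_{L_i})}{\eps_0(\chi_i',\psi_{L_i})}\right)^{m_i},
\end{equation}
since the constant $\gamma$ of $L_i$ cancels in each quotient.

Any presentation \eqref{eq:presentation} of the virtual representation
$V=0$ is $n$-bounded for some $n$. For $\psi$ of large level,
\eqref{eq:assembly} shows that the associated product is $1$. By
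Lemma~\ref{lem:criterion}, this proves the existence theorem. The right
side of \eqref{eq:assembly} is then $\eps_0(V,\psi,dx)$, which proves (b).
\end{proof}

\subsection{Equal and mixed characteristic}
The characteristic of $F$ enters only through the logarithm in
\eqref{eq:kernel}. In characteristic $p$ it can be replaced by the residue
$\Res(f\,d\xi/\xi)$, for an element $f\in F$ with a pole of large order.
The proof then goes through (Theorem~\ref{thm:equal}), so the existence
theorem is obtained for all nonarchimedean local fields. The prime $2$ is
distinguished only in the evaluation of one quadratic sum.

\subsection{Organization of the paper}
Section~\ref{sec:reduction} contains the lemmas on representations used
above. Section~\ref{sec:transform} constructs $\Phi_\psi$ and proves that
it commutes with induction. Section~\ref{sec:symmetric} compares symmetric
powers with nearby cycles, Section~\ref{sec:Gauss} treats Gauss sums, and
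Section~\ref{sec:rank-one} proves the formula in rank one.
Section~\ref{sec:equal} deals with equal characteristic.
Section~\ref{sec:main-lemmas} deduces the Main Lemmas and the value of the
induction constant.

\section{Local constants and the reduction to rank one}\label{sec:reduction}

In this section $F$ has any characteristic. The integral
\eqref{eq:rank-one} is a nonzero multiple of a classical Gauss sum. With
$a=a(\chi)$ and $d=N-a$,
\begin{equation}\label{eq:finite-sum}
 \eps_0(\chi,\psi,dx)=\chi(\pi)^{-d}\vol(\p^N)
 \sum_{u\in(\cO/\p^a)^\times}\chi(u)^{-1}\psi(\pi^du).
\end{equation}
In particular it is nonzero. A change of variable gives
\eqref{eq:scaling} for $V=\chi$.

\begin{lemma}[Brauer presentations with bounded ramification]\label{lem:Brauer}
Every virtual representation $V$ trivial on $W_F^n$ has a presentation
\eqref{eq:presentation} by $n$-bounded pairs.
\end{lemma}

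\begin{proof}
We may suppose $V$ irreducible. Then $V=V_0\otimes\omega$, where $\omega$
is unramified and $V_0$ has finite image \cite[4.10]{Deligne}. Brauer's
theorem in dimension zero \cite[Proposition~1.5]{Deligne}, applied to this
image, writes $V_0-(\dim V)\cdot1$ as an integral combination of terms
$\Ind_L^F(\chi-1)$ with $(L,\chi)$ $n$-bounded. Tensor with $\omega$ and
add $(\dim V)(\omega-1)$.
\end{proof}

\begin{lemma}[Levels and conductors in an extension]\label{lem:bounds}
Let $(L,\chi)$ be $n$-bounded, and let $e'$ and $D$ be the ramification
index and different exponent of $L/F$. Then
\[
 N(\psi_L)-2a(\chi)>e'(N-2n-1),\qquad D-e'+2\le e'n.
\]
\end{lemma}

\begin{proof}
Let $n_L$ be the value at $n$ of the inverse Herbrand function of $L/F$.
Then $W_F^n=W_L^{n_L}$ and $1\le n_L\le e'n$. Let $M$ be the Galois closure
of $L/F$, and let $y$ be the lower index for $M/F$ corresponding to the
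upper index $n$. The lower ramification groups of index $y$ for $M/F$ and
$M/L$ are trivial. Hence \cite[Chapter~IV, Proposition~4 and Lemma~3]{Serre}
give
\[
 e_{M/F}(n+1)=D_{M/F}+y+1,\qquad e_{M/L}(n_L+1)=D_{M/L}+y+1.
\]
By transitivity of the different, $n_L=e'(n+1)-D-1$. The second assertion
follows from $n_L\ge1$. Also $a(\chi)\le n_L$ and
$N(\psi_L)=e'N-D=e'(N-n-1)+n_L+1$. The first assertion follows from
$n_L\le e'n$.
\end{proof}

\begin{lemma}[Criterion for existence]\label{lem:criterion}
Suppose that the following holds over $F$ and over each of its finite
separable extensions: for every relation
$\sum_im_i\Ind_{L_i}^F(\chi_i-\chi_i')=0$, there is at least one $\psi$
such that
\begin{equation}\label{eq:relation}
 \prod_i\bigl(\eps_0(\chi_i,\psi_{L_i})/\eps_0(\chi_i',\psi_{L_i})\bigr)^{m_i}=1.
\end{equation}
Then the existence theorem holds for these fields, and $\eps_0$ satisfies
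\eqref{eq:scaling}.
\end{lemma}

\begin{proof}
The determinant of $\Ind_L^F(\chi-\chi')$ is the restriction of
$\chi/\chi'$ to $F^\times$ \cite[Proposition~1.2]{Deligne}. Replacing $\psi$
by $\psi^b$ therefore multiplies the left side of \eqref{eq:relation} by
the value at $b$ of the determinant of the zero representation. So
\eqref{eq:relation} holds for every $\psi$.

Define $\eps_0(V,\psi,dx)$ by the right side of \eqref{eq:assembly}. By
\eqref{eq:relation}, this does not depend on the presentation. It is
multiplicative, it extends \eqref{eq:rank-one}, and it satisfies
\eqref{eq:inductive} by transitivity of induction. The determinant formula
above gives \eqref{eq:scaling}. Uniqueness follows from
Lemma~\ref{lem:Brauer}.
\end{proof}

\section{The transform and its behavior under induction}\label{sec:transform}

From here to the end of Section~\ref{sec:rank-one}, $F$ is a finite
extension of $\Q_p$ and $e=v_F(p)$. We identify the residue field $\bar k$
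of $\bar F$ with the algebraic closure of $k$ in $C$.

\subsection{Witt vectors and Lang sheaves}
For a perfect $k$-algebra $R$, put $\WW(R)=W(R)\otimes_{W(k)}\cO$. Each
element has a unique expansion $x=\sum_{i\ge0}[x_i]\pi^i$, and
$\varphi(x)=\sum[x_i^q]\pi^i$. The functor $A_m(R)=\WW(R)/\pi^m$ is the
perfection of the affine space with coordinates $x_0,\ldots,x_{m-1}$. Let
$j\colon U_m\to A_m$ be the inclusion of the units, and put
$U_m^i=1+\pi^iA_m$ for $i\ge1$. We identify \'etale sheaves on a scheme
with those on its perfection.

Let $G$ be the perfection of a connected commutative algebraic group over
$k$, and let $\vartheta$ be a character of $G(k)$. The \emph{Lang sheaf}
$\cK_\vartheta$ is the local system on $G$ whose stalk at $x$ consists of
the functions $\alpha$ on $\{y:\varphi(y)=xy\}$ with
\begin{equation}\label{eq:convention}
 \alpha(cy)=\vartheta(c)\alpha(y)\qquad(c\in G(k)).
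\end{equation}
We use the following facts \cite[Sommes trig., \S\S1--2]{SGA}. The sheaf
$\cK_\vartheta$ is \emph{multiplicative}: its pullback by the group law is
$\cK_\vartheta\boxtimes\cK_\vartheta$. At a point $x$ over a finite
extension of $k$, geometric Frobenius acts by $\vartheta(\Nm x)$. The
restriction of $\cK_\vartheta$ to a connected subgroup $H$ is the Lang
sheaf of $\vartheta|_{H(k)}$, and it is geometrically trivial only if this
character is trivial. Finally, a nontrivial multiplicative sheaf on a
connected group over an algebraically closed field has
$R\Gamma_c=0$.

The logarithm series on $1+\pi\WW(R)$, extended by $\log[x]=0$, is a
homomorphism
\[
 \log\colon\WW(R)^\times\longrightarrow\pi^{-c_0}\WW(R),
\]
where $c_0\ge0$ depends only on $F$. If $i>e$ and $x\in\pi^i\WW(R)$, then
$\log(1+x)\equiv x\pmod{\pi^{i+1}}$. For $\psi$ of level $N>e$, the
logarithm thus induces a homomorphism from $U_N$ to
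$B=\pi^{-c_0}\WW/\pi^N\WW$. Let $\cA$ be the Lang sheaf of $\psi$ on $B$,
and write $\cA(x)$ for its pullback by a morphism $x$ to $B$.

\subsection{The kernel}\label{sec:kernel}
All v-sheaves below are over $\Spd C$, and $(R,R^+)$ denotes an affinoid
perfectoid algebra over $C$. A point of $Y(R,R^+)$ is an untilt
$(R^\sharp,R^{\sharp+})$ over $F$. It is determined by the kernel of
$\theta\colon\WW(R^+)\to R^{\sharp+}$. The kernels that occur are the
ideals generated by an element
\begin{equation}\label{eq:primitive}
 \xi=[\xi_0]+\pi v,\qquad v\in\WW(R^+)^\times,\quad
 \xi_0\text{ a pseudo-uniformizer of }R;
\end{equation}
see \cite[\S II.1]{FS} or \cite[\S2.3]{Fargues}. Such a $\xi$ is a unit of
$\WW(R)$, so $\log\xi$ is defined.

Let $\cT(\xi)$ be the v-sheaf of solutions $z\in\WW(R)[1/\pi]$ of
\eqref{eq:kernel}. By Lang's theorem, applied modulo each power of $\pi$,
it is an $F$-torsor, induced from a $\p^{-c_0}$-torsor. For
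$u\in\WW(R^+)^\times$, the series
\[
 s(u)=\sum_{i\ge0}\varphi^i([t]\log u)
\]
converges $[t]$-adically in $\pi^{-c_0}\WW(R^+)$. It is the unique solution
of $s-\varphi(s)=[t]\log u$ in $[t]\WW(R^+)[1/\pi]$, and
$s(uu')=s(u)+s(u')$. The maps $z\mapsto z+s(u)$ from $\cT(\xi)$ to
$\cT(u\xi)$ are therefore a descent datum. We obtain an $F$-torsor $\cT$
on $Y$. It is $W_\Omega$-equivariant, because $W_\Omega$ fixes $t$.

A representation $V$ of $W_F$ is a Weil local system on $\Spd F$. Its
pullback to $Y$ is a $W_\Omega$-equivariant local system with finite
monodromy. As an $I_\Omega$-equivariant local system it depends only on
$V|_{I_F}$. For a $\Qlb$-local system $\cF$ with finite monodromy on a
v-sheaf $X$, choose a lattice $\cF_0$ over the integers of a finite
extension of $\Q_\ell$, and put
\[
 H^i(X,\cF)=H^i\bigl(R\varprojlim\nolimits_mR\Gamma(X,\cF_0/\ell^m)\bigr)\otimes\Qlb.
\]
This is an additive functor of $\cF$, independent of the lattice.

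\begin{definition}[The transform]
Let $\cL_\psi$ be the local system associated with $\cT$ and $\psi$ by the
convention \eqref{eq:convention}. Put
$\Phi_\psi(V)=H^1(Y,V\otimes\cL_\psi)$.
\end{definition}

\begin{proposition}[Induction]\label{prop:induction}
Let $K/F$ be finite with residue field $k'$, and put $\Omega'=k'((t))$. Let
$Y_K$ and $\tau_K$ be defined for $K$ as $Y$ and $\tau$ are for $F$. For
every representation $V'$ of $W_K$ and every $\psi$,
\[
 H^i(Y,\Ind_K^FV'\otimes\cL_\psi)\simeq
 \Ind_{\Omega'}^{\Omega}H^i(Y_K,V'\otimes\cL_{\psi_K}).
\]
If $\Phi_{\psi_K}(V')$ is finite-dimensional and continuous, then
\[
 \det\bigl(-\tau\mid\Phi_\psi(\Ind_K^FV')\bigr)
 =\det\bigl(-\tau_K\mid\Phi_{\psi_K}(V')\bigr).
\]
\end{proposition}

\begin{proof}
Put $f'=[k':k]$. The finite \'etale cover $\Spd K\times_{\Spd k}\Spd C$ of
$Y$ is the disjoint union of $f'$ translates of $Y_K$ under $W_\Omega$, and
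the stabilizer of $Y_K$ is $W_{\Omega'}$. By the projection formula, the
first assertion follows once we construct a $W_{\Omega'}$-equivariant map
of torsors $\cT_K\to\cT|_{Y_K}$ compatible with $\Tr_{K/F}$. It suffices to
treat unramified and totally ramified extensions.

If $K/F$ is unramified, the rings $\WW(R)$ and the generators $\xi$ are
the same for both fields, and the Frobenius for $K$ is $\varphi^{f'}$. Take
the map $z\mapsto\sum_{i=0}^{f'-1}\varphi^i(z)$.

If $K/F$ is totally ramified, its Witt ring is $\WW(R)\otimes_\cO\cO_K$,
with the same Frobenius. Let $\xi_K$ generate the kernel of $\theta$ for
$K$. Its norm $\xi$ is a multiple of $\xi_K$, so $\theta(\xi)=0$. In
$\WW(R^+/R\nil)$, where $R\nil$ is the ideal of topologically nilpotent
elements, $\xi$ is $\pi$ times a unit. Hence $\xi$ generates the kernel of
$\theta$ for $F$. Since $\log\xi=\Tr_{K/F}\log\xi_K$, we may take the map
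$z\mapsto\Tr_{K/F}z$.

In both cases the map respects the descent data, by the uniqueness of
$s(u)$. This proves the first assertion.

The element $\tau$ permutes the $f'$ summands of the induced representation
cyclically. The left side of the second assertion is therefore
$\det(-\tau^{f'}\mid\Phi_{\psi_K}(V'))$. Now $\tau^{f'}$ represents the
transfer of $\tau$ to $W_{\Omega'}^{\mathrm{ab}}$, so it corresponds to
$-t\in\Omega'^\times$.
\end{proof}

\section{Symmetric powers and nearby cycles}\label{sec:symmetric}

In Sections~\ref{sec:symmetric}--\ref{sec:rank-one} we fix a character
$\chi$ of $F^\times$ and put $a=a(\chi)$. Until
Proposition~\ref{prop:rank-one} we assume
\begin{equation}\label{eq:standing}
 \chi(\pi)=1,\qquad N\ge2a+5e.
\end{equation}
On $U_N\times\mathbf A^1_k$, with coordinates $(u,t)$, put
\[
 \cM=\cK_{\chi^{-1}}(u)\otimes\cA(-[t]\log u).
\]
This local system is multiplicative in $u$, and its fibre at $t=0$ is
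$\cK_{\chi^{-1}}$. By \eqref{eq:standing},
\begin{equation}\label{eq:primitivity}
 \text{for $t\ne0$, the restriction of $\cM$ to $U_N^{N-1}$ is a nontrivial Artin--Schreier sheaf.}
\end{equation}
Let $\eta=\Spec\Omega$ be the generic point of $\Spec k[[t]]$, and define
\[
 \cN=R\Psi(Rj_*\cM_\eta).
\]
It is a constructible complex on $A_{N,\bar k}$ with a continuous action
of the Galois group of $\Omega$.

\subsection{Results used}
We recall the theorems needed below. The coefficients form a finite ring
$\Lambda$ of $\ell$-power order, a quotient of the integers of a finite
extension of $\Q_\ell$.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C:compare} For local systems on locally spatial diamonds,
\'etale cohomology agrees with v-cohomology. It turns cofiltered limits of
spatial diamonds into colimits
\cite[Propositions~14.7--14.9]{Scholze}. On an open subspace of the
analytification of a $C$-variety it agrees with Berkovich's \'etale
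cohomology (\cite[Lemma~15.6]{Scholze}, \cite[Theorem~8.3.5]{Huber}).
\item\label{C:qcqs} For a quasicompact and quasiseparated map of small
v-sheaves, the derived direct image of a local system is an \'etale complex
whose formation commutes with all base changes
\cite[Proposition~17.6]{Scholze}.
\item\label{C:smooth} Derived direct images commute with base change along
separated cohomologically smooth maps of locally spatial diamonds, and
$Y\to\Spd C$ is such a map \cite[Propositions~23.16 and~24.5]{Scholze}.
\item\label{C:Berk} On Berkovich spaces, $Rg_!$ commutes with passage to
geometric fibres, and smooth spaces satisfy Poincar\'e duality. For a map
$g$ of $C$-varieties and constructible coefficients, $Rg_!$ and $Rg_*$
commute with analytification \cite[\S\S5.3, 7.1, 7.3, 7.5]{Berk93}.
\item\label{C:tube} Let $X$ be of finite type over $k[[t]]$, and let $\cF$
be a constructible complex on $X_\eta$. For a closed point $x$ of
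$X_{\bar k}$, the stalk $(R\Psi\cF)_x$ is canonically the cohomology of the
tube $]x[\,\subset X_C\an$ of points reducing to $x$, with coefficients in
$\cF$ \cite[Theorem~3.1 and Corollary~3.5]{Berk96}.
\item\label{C:factor} Let $C'\supset C$ be a complete algebraically closed
field. Let $\xi\in\WW(\cO_{C'})$ have $\xi_0\ne0$, $|\xi_i|<1$ for $i<d$,
and $|\xi_d|=1$. Then $\xi$ is a unit times a product of $d$ elements
$\pi-[x]$ with $0<|x|<1$ \cite[Th\'eor\`eme~2.4.1]{FF}.
\end{enumerate}
Every isomorphism constructed below is functorial for automorphisms of $C$
over $\Omega$, and is therefore $W_\Omega$-equivariant.

\subsection{Divisors and the Lubin--Tate torsor}
Let $\WW(R\nil)$ be the kernel of $\WW(R^+)\to\WW(R^+/R\nil)$. It consists
of the elements all of whose coordinates lie in $R\nil$, and the quotient
has no $\pi$-torsion. For $d\ge1$, define v-sheaves by
\[
 \GG(R,R^+)=1+\WW(R\nil),\qquad
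 P^d(R,R^+)=\{\xi\in\pi^d+\WW(R\nil):\xi_0\in R^\times\}.
\]
The group $\GG$ acts freely on $P^d$. Let $\Div^d=P^d/\GG$ be the quotient
v-sheaf.

The elements of $P^1$ have the form \eqref{eq:primitive}, and conversely
$\xi/v\in P^1$ in the notation of \eqref{eq:primitive}. Two elements of
$P^1$ generate the same ideal exactly when their quotient lies in $\GG$.
Hence $\Div^1=Y$. Multiplication defines a map invariant under the
symmetric group $\mathfrak S_d$,
\[
 \Sigma_d\colon Y^d\longrightarrow\Div^d.
\]

Over $C$, the sheaf $\cM$ is associated with the character
$(\chi^{-1},\psi)$ of the covering group of
\[
 \widetilde U=\{(u,y,z)\in U_N\times U_N\times B:
 \varphi(y)=uy,\ z-\varphi(z)=[t]\log u\}\longrightarrow U_N.
\]
This is a homomorphism of commutative groups. If $u\in\GG$, then $u-1$ is
divisible modulo $\pi^N$ by $[\varpi]$ for some pseudo-uniformizer
$\varpi$. Hence $y(u)=\prod_{i\ge0}\varphi^i(u)^{-1}$ converges modulo
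$\pi^N$. It is the only solution of $\varphi(y)=uy$ in the image of $\GG$.
The homomorphism $u\mapsto(u,y(u),s(u))$ lifts $\GG\to U_N$ to
$\widetilde U$.

Using this lift, the pullback of $\cM$ by $P^d\to U_N$ descends to a local
system $\cM^{(d)}$ on $\Div^d$. Multiplication in the commutative group
$\widetilde U$ gives an $\mathfrak S_d$-equivariant isomorphism
\begin{equation}\label{eq:box}
 \Sigma_d^*\cM^{(d)}\simeq(\cM^{(1)})^{\boxtimes d}.
\end{equation}

\begin{lemma}[Comparison with class field theory]\label{lem:LT}
On $Y$ one has $\cM^{(1)}\simeq\chi\otimes\cL_\psi$.
\end{lemma}

\begin{proof}
The factor $\cA(-[t]\log\xi)$ descends to $\cL_\psi$ by definition. It
remains to identify the descent of the torsor $\varphi(y)=\xi y$.

Let $Q(X)=\pi X+X^q$, and let $[c]_Q$, for $c\in\cO$, be the endomorphisms
of its Lubin--Tate group. The Lubin--Tate $\cO^\times$-torsor over an
untilt $R^\sharp$ consists of the sequences $\lambda=(\lambda_i)_{i\ge1}$
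with $\lambda_1^{q-1}=-\pi$ and $Q(\lambda_{i+1})=\lambda_i$. In our
normalization of reciprocity, $\pi$ acts trivially on this torsor and
$c\in\cO^\times$ acts by $[c]_Q$ \cite{LT}. Since $\chi(\pi)=1$, the local
system $\chi$ consists of the functions $\alpha$ on the torsor with
\begin{equation}\label{eq:LT-convention}
 \alpha([c]_Q\lambda)=\chi(c)^{-1}\alpha(\lambda).
\end{equation}

A sequence $\lambda$ defines a topologically nilpotent element
$\omega=(\lambda_i\bmod\pi)_{i\ge1}$ of
$R^+=\varprojlim_{x\mapsto x^q}R^{\sharp+}/\pi$. If $x\equiv x'\pmod\pi$,
the iterates of $Q$ satisfy
$Q^{\circ i}(x)\equiv Q^{\circ i}(x')\pmod{\pi^{i+1}}$. Therefore
\[
 y_\lambda=\lim_{i\to\infty}Q^{\circ i}([\omega^{1/q^i}])\in\WW(R\nil)
\]
exists and satisfies
\[
 \varphi(y_\lambda)=Q(y_\lambda),\qquad
 \theta(\varphi^{1-i}y_\lambda)=\lambda_i\quad(i\ge1).
\]
These conditions characterize $y_\lambda$: the second determines it modulo
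$\pi$, and the first gives $y_\lambda=Q^{\circ i}(\varphi^{-i}y_\lambda)$.

Put $\xi_\lambda=\pi+y_\lambda^{q-1}$. It lies in $\ker\theta$ and is
congruent to $\pi$ modulo $\WW(R\nil)$. It is thus a generator of
$\ker\theta$ belonging to $P^1$. Moreover
$\varphi(y_\lambda)=\xi_\lambda y_\lambda$, and $y_\lambda$ is a unit of
$\WW(R)$. So $\lambda\mapsto(\xi_\lambda,y_\lambda)$ maps the Lubin--Tate
torsor to the descended Lang torsor.

For $\lambda'=[c]_Q\lambda$, the characterization gives
$y_{\lambda'}=[c]_Q(y_\lambda)=cy_\lambda w$ with
$w\in1+y_\lambda\WW(R^+)\subset\GG$. Then
$\xi_{\lambda'}=\xi_\lambda\varphi(w)/w$. Hence
$(\xi_{\lambda'},y_{\lambda'})$ and $(\xi_\lambda,cy_\lambda)$ lie in the
same $\GG$-orbit, and our map is $\cO^\times$-equivariant. Comparing
\eqref{eq:convention} with \eqref{eq:LT-convention} proves the lemma.
\end{proof}

\begin{lemma}[The sum map]\label{lem:sum-map}
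The map $\Sigma_d$ is quasicompact and quasiseparated. Its fibre over a
geometric point $S=\Spa(C',C'^+)\to P^d$ is a nonempty finite disjoint
union of copies of $S$, permuted transitively by $\mathfrak S_d$.
\end{lemma}

\begin{proof}
The case $d=1$ is clear, and we argue by induction. The first assertion is
v-local on the target. Let $S=\Spa(R,R^+)$ and $\xi\in P^d(S)$. The product
$Y\times S$ is the diamond of $Y_S=\Spa\WW(R^+)\setminus\{\pi[t]=0\}$. Let
$Z\subset Y\times S$ be the closed locus where $\theta(\xi)=0$.

Choose a pseudo-uniformizer $\varpi$ dividing $\xi_0,\ldots,\xi_{d-1}$ in
$R^+$. Then $\xi\equiv[\xi_0]\pmod\pi$, and $\xi$ is congruent modulo
$[\varpi]$ to $\pi^d$ times a unit. Hence $Z$ lies in the rational subset
\[
 |[\xi_0]|\le|\pi|\ne0,\qquad|\pi|^d\le|[\varpi]|\ne0.
\]
So $Z\to S$ is quasicompact and quasiseparated.

At a point of $Z$, let $\xi'\in P^1$ generate $\ker\theta$. Then
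$\xi/\xi'\in P^{d-1}$, and this defines a map $Z\to\Div^{d-1}$. The first
projection $Y^d\times_{\Div^d}S\to Z$ is the base change of $\Sigma_{d-1}$
by this map. The first assertion follows.

Let $S$ be a geometric point. By \ref{C:factor}, $\xi$ is a unit times a
product of $d$ elements of $P^1$. Reduction modulo $\WW(R\nil)$ shows that
the unit lies in $\GG$. The factors define $d$ sections of $Y\times S$, any
two of which are equal or disjoint, and $Z$ is their union. By the
description above and induction, the fibre of $\Sigma_d$ consists of one
copy of $S$ for each ordering of this multiset of sections.
\end{proof}

\subsection{The comparison}
Let $\DD$ be the open unit disc, so that $\DD(R,R^+)=R\nil$.

\begin{lemma}[Acyclicity of polydiscs]\label{lem:acyclic}
Let $g\colon X'\to X$ be a map of small v-sheaves which is, v-locally on
$X$, the projection $X\times\DD^{\mathbf N}\to X$. For every local system
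$\cF$ of finite free $\Lambda$-modules,
$R\Gamma(X,\cF)\simeq R\Gamma(X',g^*\cF)$.
\end{lemma}

\begin{proof}
It suffices to prove that $\cF\simeq Rg_*g^*\cF$ on the v-site. This is a
local statement, so it is enough to show
$R\Gamma(S,\Lambda)\simeq R\Gamma(S\times\DD^{\mathbf N},\Lambda)$ for $S$
affinoid perfectoid. A closed disc over a geometric point has the
cohomology of a point, because $\ell\ne p$. By \ref{C:qcqs}, the product of
$S$ with finitely many closed discs has the cohomology of $S$. By
\ref{C:compare}, so does its product with countably many. Finally,
$\DD^{\mathbf N}$ is the filtered union, as a sheaf, of products of closed
discs of radii less than $1$. Cohomology turns this union into the derived
limit of a constant system.
\end{proof}

\begin{proposition}[Symmetric powers as stalks]\label{prop:symmetric}
The graded space $H=H^*(Y,\chi\otimes\cL_\psi)$ is a finite-dimensional
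continuous representation of $W_\Omega$. For $1\le d<N$,
\[
 \Sym^dH\simeq H^*(\cN_{\pi^d}),
\]
where the symmetric power is formed with the Koszul sign rule.
\end{proposition}

\begin{proof}
We first use finite coefficients $\Lambda$. Consider the maps
\[
 \Div^d\longleftarrow P^d\longrightarrow{}]\pi^d[\,\cap U_N\an.
\]
The first is a torsor under $\GG\simeq\DD^{\mathbf N}$. The second forgets
the coordinates $\xi_i\in R\nil$ with $i\ge N$.
Lemma~\ref{lem:acyclic} applies to both. Together with \ref{C:compare},
\ref{C:Berk} and \ref{C:tube}, it gives
\begin{equation}\label{eq:div-stalk}
 R\Gamma(\Div^d,\cM^{(d)})\simeq
 R\Gamma\bigl(\,]\pi^d[\,\cap U_N\an,\cM\bigr)\simeq\cN_{\pi^d}.
\end{equation}
The last complex is perfect over $\Lambda$, compatibly with reduction of
coefficients. Taking $d=1$ and using Lemma~\ref{lem:LT}, we obtain the first
assertion.

By \ref{C:smooth}, the direct image of the last factor of
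$(\cM^{(1)})^{\boxtimes d}$ under $Y^d\to Y^{d-1}$ is the constant complex
$R\Gamma(Y,\cM^{(1)})$. This complex is perfect, so the projection formula
and induction give the K\"unneth isomorphism
\begin{equation}\label{eq:Kunneth}
 R\Gamma\bigl(Y^d,(\cM^{(1)})^{\boxtimes d}\bigr)\simeq R\Gamma(Y,\cM^{(1)})^{\otimes d}.
\end{equation}

By Lemma~\ref{lem:sum-map} and \ref{C:qcqs}, the complex
$R\Sigma_{d*}\Sigma_d^*\cM^{(d)}$ is a sheaf in degree zero whose
$\mathfrak S_d$-invariants are $\cM^{(d)}$. Summation over $\mathfrak S_d$
gives a map from it to $\cM^{(d)}$. The two composites of this map with the
inclusion are $d!$ and $\sum_{\sigma\in\mathfrak S_d}\sigma$. After passing
to the limit and inverting $\ell$, we obtain
\[
 H^*(\Div^d,\cM^{(d)})\simeq H^*(Y^d,\Sigma_d^*\cM^{(d)})^{\mathfrak S_d}.
\]
By \eqref{eq:box} and \eqref{eq:Kunneth}, the right side is $\Sym^dH$. Now
apply \eqref{eq:div-stalk}.
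\end{proof}

\section{The Fourier transform and Gauss sums}\label{sec:Gauss}

Let $1\le m\le N$, and let $T$ be an affine $k$-scheme. For a bounded-below
complex $\cF$ on $A_m\times T$, put
\[
 \FT(\cF)=R\pr_{2!}\bigl(\pr_1^*\cF\otimes\cA(\pi^{N-m}xy)\bigr),
\]
where $x,y$ are the first two coordinates of $A_m\times A_m\times T$. This
is the Fourier--Deligne transform of a unipotent group \cite{Saibi}, without
the usual shift. We include the two standard properties that we need.

\begin{lemma}[Inversion and nearby cycles]\label{lem:Fourier}
One has $\FT\circ\FT\simeq[-1]^*(-m)[-2m]$. For $\cF$ on $A_m\times\eta$,
there is a Galois-equivariant isomorphism
$\FT(R\Psi\cF)\simeq R\Psi\FT(\cF)$.
\end{lemma}

\begin{proof}
It suffices to use finite coefficients. For a geometric point $x\ne0$ of
$A_m$, the sheaf $\cA(\pi^{N-m}xy)$ is multiplicative and nontrivial in $y$.
It has $p$-power order, so it stays nontrivial modulo $\ell$, and its
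$R\Gamma_c$ vanishes. For $x=0$, its $R\Gamma_c$ is $\Lambda(-m)[-2m]$.
Proper base change and the projection formula give the inversion formula
over every $T$.

Thus $\FT$ is an equivalence for every $T$, and it commutes with pullback
along every map $T'\to T$. Passing to right adjoints, it commutes with
derived direct image along every such map. The functor $R\Psi$ is composed
of pullback to $\bar\eta$, direct image to the normalization of
$\Spec k[[t]]$ in $\bar\eta$, and pullback to the closed point. This gives
the isomorphism, which is equivariant by naturality.
\end{proof}

\begin{lemma}[Gauss lines]\label{lem:Gauss-line}
Let $\cK$ be a multiplicative $\Qlb$-local system of rank one and finite
order on $U_m$ over an algebraically closed field. If $m\ge2$, suppose that
$\cK$ is nontrivial on $U_m^{m-1}$. Then
\[
 G(\cK)=R\Gamma_c\bigl(U_m,\cK\otimes\cA(\pi^{N-m}u)\bigr)
\]
is one-dimensional and lies in degree $m$.
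\end{lemma}

\begin{proof}
For $m=1$ this is \cite[Sommes trig., Proposition~4.2]{SGA}. Let $m\ge2$.
If $y$ is not a unit, then $uy$ is constant as $u$ runs through a coset of
$U_m^{m-1}$, so $\FT(j_!\cK)$ vanishes at $y$. Over the units, substitute
$u\mapsto uy^{-1}$. This gives
\[
 \FT(j_!\cK)\simeq j_!\cK^{-1}\otimes G(\cK).
\]
By inversion, $G(\cK)\otimes G(\cK^{-1})$ is a line in degree $2m$. Each
factor is therefore a line. Each lies in degree at least $m$, since $U_m$
is the perfection of a smooth affine variety of dimension $m$.
\end{proof}

Let $\cG$ be the direct image with compact supports of $\cM\otimes\cA(u)$
under $U_N\times\mathbf A^1\to\mathbf A^1$. The next calculation is a form
of the stable twist formula; compare \cite[\S4]{UedaFML}.

\begin{proposition}[The generic Gauss line]\label{prop:stationary}
The stalk $\cG_{\bar\eta}$ is a line in degree $N$, on which $\tau$ acts by
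$(-1)^N\gamma(\psi,dx)/\vol(\p^N)$.
\end{proposition}

\begin{proof}
By \eqref{eq:primitivity} and Lemma~\ref{lem:Gauss-line}, every stalk of
$\cG$ over $t\ne0$ is a line in degree $N$.

\smallskip
\noindent\emph{Step 1: stationary phase.}
Put $r=\lfloor(N-e)/2\rfloor$ and $r'=N-r$. By \eqref{eq:standing},
\begin{equation}\label{eq:depths}
 r'\ge r\ge a+2e,\qquad 2r'\ge N+e,\qquad 3r\ge N+e.
\end{equation}
Since $v_F(i)\le(i-2)e$ for $i\ge3$, we have, modulo $\p^N$,
\begin{equation}\label{eq:log}
 \log(1+x)\equiv x-x^2/2\quad(x\in\p^r),\qquad
 \log(1+w)\equiv w\quad(w\in\p^{r'}).
\end{equation}
Let $t\in k^\times$. By the trace formula, Frobenius acts on the line
$\cG_t$ by $(-1)^NS(t)$, where
\begin{align*}
 S(t)&=\sum_{u\in(\cO/\p^N)^\times}\chi(u)^{-1}\psi(u-[t]\log u)\\
 &=\chi([t])^{-1}\sum_{v\in(\cO/\p^N)^\times}\chi(v)^{-1}\psi\bigl([t](v-\log v)\bigr).
\end{align*}
Replacing $v$ by $v(1+w)$ with $w\in\p^{r'}$ multiplies the summand by
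$\psi([t](v-1)w)$. Averaging over $w$ leaves only the terms $v=1+x$ with
$x\in\p^r$. For these, $\chi(v)=1$ and $v-\log v\equiv1+x^2/2$. Hence
\begin{equation}\label{eq:S}
 S(t)=\chi([t])^{-1}\psi([t])\,g(t),\qquad
 g(t)=\sum_{x\in\p^r/\p^N}\psi([t]x^2/2).
\end{equation}
Averaging over $x\mapsto x+w$ in the same way shows that
$\int_{\p^s}\psi(x^2/2)\,dx$ is independent of $s\le r$. Thus
$g(1)=\gamma(\psi,dx)/\vol(\p^N)$.

\smallskip
\noindent\emph{Step 2: dependence on $t$.}
Let $\nu$ be the quadratic character of $k^\times$ if $p$ is odd, and the
trivial character if $p=2$. Then
\begin{equation}\label{eq:g}
 g(t)=\nu(t)^Ng(1).
\end{equation}
For $p=2$, this holds because $[t]$ is the square of a unit. For odd $p$,
averaging over $w\in\p^{\lceil N/2\rceil}$ restricts the sum to
$x\in\p^{\lfloor N/2\rfloor}$. The sum is then $q^{N/2}$ for even $N$, and
$q^{(N-1)/2}$ times a quadratic Gauss sum over $k$ for odd $N$. This proves
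\eqref{eq:g}.

\smallskip
\noindent\emph{Step 3: evaluation at $\tau$.}
Steps 1 and 2 apply to every finite unramified extension of $F$, with
$\chi\circ\Nm$ and $\psi\circ\Tr$, since $a$, $e$ and $N$ do not change. Let
$\vartheta(t)=\chi([t])^{-1}\nu(t)^N$, a character of $k^\times$. By
\eqref{eq:S} and \eqref{eq:g}, the sheaf
\[
 \mathcal H^N(\cG)\otimes\cK_\vartheta(t)^{-1}\otimes\cA([t])^{-1}
\]
on $\mathbf G_m$ has a constant trace function over each finite extension of
$k$. By Chebotarev's theorem, it is isomorphic on a dense open set to the
geometrically constant sheaf defined by its stalk at $1$. On this stalk
Frobenius acts by $(-1)^Ng(1)$, and $\tau$ is a lift of geometric Frobenius.

It remains to see that $\tau$ acts trivially on the two twisting sheaves.
The sheaf $\cA([t])$ is lisse at $t=0$, with trivial Frobenius there. The
sheaf $\cK_\vartheta(t)$ is trivialized by the abelian extension $\Omega(y)$
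with $y^{q-1}=t$, and $-t$ is the norm of $-y$.
\end{proof}

\section{The formula in rank one}\label{sec:rank-one}

\begin{lemma}[The stalk at the origin]\label{lem:origin}
One has $\cN_0=0$.
\end{lemma}

\begin{proof}
We use finite coefficients. By \ref{C:Berk} and \ref{C:tube},
$\cN_0=R\Gamma(T,\cM)$ with $T={}]0[\,\cap U_N\an$. By Poincar\'e duality it
suffices to show that $R\Gamma_c(T,\cM^{-1})=0$.

Write $u=[u_0]w$ with $w\in U_N^1$, so that $U_N=\mathbf G_m\times U_N^1$.
The restriction of $\cM$ to each $\mathbf G_m\times\{w\}$ is a tame Kummer
sheaf, possibly trivial. The fibre of $T$ over $w$ is the punctured disc
\[
 0<|u_0|<\max(1,|w_1|,\ldots,|w_{N-1}|)^{-1}.
\]
For a tame Kummer sheaf, the inclusion of such a disc in $\mathbf G_m\an$
induces an isomorphism on cohomology, and hence on cohomology with compact
supports. Projecting to $U_N^1$ and using \ref{C:Berk}, we obtain
\[
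 R\Gamma_c(T,\cM^{-1})\simeq R\Gamma_c(U_N\an,\cM^{-1})\simeq R\Gamma_c(U_{N,C},\cM^{-1}).
\]
The last complex vanishes by \eqref{eq:primitivity}, on integrating first
over the cosets of $U_N^{N-1}$.
\end{proof}

Put $d=N-a$, and regard $\cK_{\chi^{-1}}$ also as a sheaf on $U_a$. By
Lemma~\ref{lem:Gauss-line},
\[
 G(\chi)=R\Gamma_c\bigl(U_{a,\bar k},\cK_{\chi^{-1}}\otimes\cA(\pi^du)\bigr)
\]
is a line in degree $a$. By the trace formula and \eqref{eq:finite-sum},
$\tau$ acts on it by
\begin{equation}\label{eq:special}
 (-1)^a\eps_0(\chi,\psi,dx)/\vol(\p^N).
\end{equation}

\begin{proposition}[The stalk at $\pi^d$]\label{prop:stalk}
There is an isomorphism of graded representations of $W_\Omega$
\[
 H^*(\cG_{\bar\eta})\simeq H^*(\cN_{\pi^d})\otimes H^*(G(\chi)).
\]
\end{proposition}

\begin{proof}
We compute $\FT(\cN)_1=R\Gamma_c(A_{N,\bar k},\cN\otimes\cA(x))$ in two
ways. Let $\mu\colon U_N\times A_N\to A_N$ be multiplication. It is
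isomorphic to a projection, and $\cM$ is lisse and multiplicative on
$U_N\times\Spec k[[t]]$. Smooth base change therefore gives
\begin{equation}\label{eq:equivariance}
 \mu^*Rj_*\cM_\eta\simeq\cM_\eta\boxtimes Rj_*\cM_\eta,\qquad
 \mu^*\cN\simeq\cK_{\chi^{-1}}\boxtimes\cN.
\end{equation}

\smallskip
\noindent\emph{Step 1: the generic fibre.}
Every non-unit of $A_N$ is fixed by $U_N^{N-1}$. By \eqref{eq:primitivity}
and \eqref{eq:equivariance}, the stalk of $Rj_*\cM_\eta$ at such a point is
zero. Thus $Rj_*\cM_\eta=j_!\cM_\eta$. The substitution $u\mapsto uy^{-1}$
identifies the restriction of $\FT(j_!\cM_\eta)$ to $U_N\times\eta$ with
$\cM_\eta^{-1}\otimes\cG_\eta$. The sheaf $\cM^{-1}$ is lisse over
$k[[t]]$ and trivial along the unit section. So the nearby cycles of this
complex have stalk $\cG_{\bar\eta}$ at $1$. By Lemma~\ref{lem:Fourier},
\[
 \FT(\cN)_1\simeq\cG_{\bar\eta}.
\]

\smallskip
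\noindent\emph{Step 2: the special fibre.}
Stratify $A_N$ by the origin and the orbits $O_i=\pi^iU_N$ for $0\le i<N$.
The origin contributes nothing, by Lemma~\ref{lem:origin}. The map
$U_N\to O_i$, $u\mapsto\pi^iu$, is a projection whose fibres are affine
spaces of dimension $i$. By \eqref{eq:equivariance},
\begin{equation}\label{eq:orbit}
 R\Gamma_c(O_{i,\bar k},\cN\otimes\cA(x))(-i)[-2i]\simeq
 \cN_{\pi^i}\otimes R\Gamma_c\bigl(U_{N,\bar k},\cK_{\chi^{-1}}\otimes\cA(\pi^iu)\bigr).
\end{equation}

Suppose $i>d$. Then $a\ge2$. The element $\pi^iu$ is constant on the cosets
of $U_N^{a-1}$, and $\cK_{\chi^{-1}}$ is nontrivial on this subgroup. So the
last factor of \eqref{eq:orbit} vanishes.

Suppose $i<d$, and put $c=N-i-1\ge a$. The sheaf $\cK_{\chi^{-1}}$ is
constant on the cosets $u+\pi^cA_N$, and $\cA(\pi^ix)$ is nontrivial on the
additive group $\pi^cA_N$. So the last factor vanishes again.

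For $i=d$, the sheaf in the last factor is pulled back from $U_a$, and that
factor is $G(\chi)(-d)[-2d]$. Only this orbit contributes, and
$\FT(\cN)_1\simeq\cN_{\pi^d}\otimes G(\chi)$.
\end{proof}

\begin{proposition}[Rank one]\label{prop:rank-one}
Let $\chi$ be any character of $F^\times$, and let $\psi$ have level
$N\ge2a(\chi)+5e$. Then $H^i(Y,\chi\otimes\cL_\psi)=0$ for $i\ne1$, the
representation $\Phi_\psi(\chi)$ is continuous of dimension $N-a(\chi)$, and
\[
 \det\bigl(-\tau\mid\Phi_\psi(\chi)\bigr)=\gamma(\psi,dx)/\eps_0(\chi,\psi,dx).
\]
\end{proposition}

\begin{proof}
Assume first that $\chi(\pi)=1$. Put $H=H^*(Y,\chi\otimes\cL_\psi)$ and
$d=N-a(\chi)\ge1$. By Propositions~\ref{prop:symmetric},
\ref{prop:stationary} and~\ref{prop:stalk}, and by \eqref{eq:special},
$\Sym^dH$ is a line in degree $d$ on which $\tau$ acts by
\[
 (-1)^d\gamma(\psi,dx)/\eps_0(\chi,\psi,dx).
\]
A nonzero class in $H$ of even degree $2i$ would have a nonzero $d$th power
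in degree $2id\ne d$. So $H$ lies in odd degrees, and $\Sym^dH$ is the
ordinary exterior power $\bigwedge^dH$. This space is a line, so
$\dim H=d$. Its degree is $d$, so $H=H^1$. Thus
$\Sym^dH=\det\Phi_\psi(\chi)$, and the formula follows.

If $\omega$ is unramified, the local system $\omega$ comes from $\Spd k$.
Twisting $\chi$ by $\omega$ leaves the cohomology groups and the action of
$I_\Omega$ unchanged, and multiplies the action of $\tau$ by $\omega(\pi)$.
By \eqref{eq:finite-sum}, both sides of the formula are multiplied by
$\omega(\pi)^d$. This gives the general case.
\end{proof}

\section{Equal characteristic}\label{sec:equal}

Let $F=k((\pi))$. Now $\WW(R)=R[[\pi]]$, $[x]=x$, and $Y$ is the punctured
perfectoid open unit disc over $C$. Fix a nontrivial character $\psi_0$ of
$\F_p$, and write $\psi_k=\psi_0\circ\Tr_{k/\F_p}$. For $f\in F$ with
$df\ne0$, put
\[
 \psi(x)=\psi_k(\Res(x\,df)),\qquad
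 h(u)=\Res(f\,du/u)\in R\quad(u\in R[[\pi]]^\times).
\]
The level of $\psi$ is $N=-v_F(df)$. Replace \eqref{eq:kernel} by the
$k$-torsor
\[
 z^q-z=t\,h(\xi).
\]
It descends to $Y$ as in Section~\ref{sec:kernel}, using
$s(u)=-\sum_{i\ge0}(t\,h(u))^{q^i}$. Let $\cL_f$ be the local system obtained
from it and $\psi_k$, and put $\Phi_f(V)=H^1(Y,V\otimes\cL_f)$. The role of
$v_F(p)$ is played by
\[
 e=e_F(f)=v_F(df)-v_F(f)+2\ge1.
\]
With $r=\lfloor(N-e)/2\rfloor$, put
\[
 \gamma_f=\vol(\p^N)\sum_{x\in\p^r/\p^N}\psi_k\bigl(-\Res(fx\,\mathrm dx)\bigr),
\]
where $\mathrm dx$ denotes the differential of $x$. For odd $p$, the summand
is $\psi(x^2/2)$.

\begin{theorem}[Equal characteristic]\label{thm:equal}
Let $V$ be trivial on $W_F^n$, and let $f$ have a pole of order $N-1$ prime
to $p$, with $N\ge7n+1$. Then the conclusions of Theorem~\ref{thm:main} hold
with $\cL_f$, $\Phi_f$ and $\gamma_f$ in place of $\cL_\psi$, $\Phi_\psi$ and
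$\gamma(\psi,dx)$. In part (c), $K/F$ is separable and the same $f$ is used
over $K$.
\end{theorem}

\begin{proof}
The facts \ref{C:compare}--\ref{C:factor} hold for $F$: the disc $Y$ is
cohomologically smooth, and \ref{C:factor} is Weierstrass preparation.
Lubin--Tate theory applies with the same polynomial $Q$. Let $\cA$ be the
Lang sheaf of $\psi$ on $A_N$, and put
$\cM=\cK_{\chi^{-1}}(u)\otimes\cK_{\psi_k}(t\,h(u))$. Like the logarithm, $h$
is a homomorphism that vanishes on constants. We check the three further
properties of the logarithm that were used.

\smallskip
\noindent\emph{Compatibility with norms.}
For $K/F$ separable, the residue commutes with the trace. So the additive
character of $K$ defined by $f$ is $\psi_K$. If $K/F$ is totally ramified,
then also $h_F(\Nm\xi_K)=h_K(\xi_K)$, and the two $k$-torsors coincide. The
unramified case is unchanged. This proves Proposition~\ref{prop:induction}.

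\smallskip
\noindent\emph{Linearization.}
Let $f$ be any element with $df\ne0$ and $N\ge2a(\chi)+5e$, so that
\eqref{eq:depths} holds. For $x\in\pi^iR[[\pi]]$ with $i\ge1$,
\[
 h(1+x)=\sum_{m\ge1}(-1)^{m-1}\Res(fx^{m-1}\,\mathrm dx).
\]
The first term is $-\Res(x\,df)$. The $m$th term vanishes if $mi\ge N+e-1$,
since $v_F(f)=2-N-e$. By \eqref{eq:depths}, the congruences \eqref{eq:log}
are replaced by
\begin{align*}
 h(1+x)&=-\Res(x\,df)-\Res(fx\,\mathrm dx)&&(x\in\pi^rR[[\pi]]),\\
 h(1+w)&=-\Res(w\,df)&&(w\in\pi^{r'}R[[\pi]]).
\end{align*}
In particular, $h$ factors through $U_N$, and \eqref{eq:primitivity} holds.

\smallskip
\noindent\emph{The quadratic sum.}
With these identities, Step~1 of Proposition~\ref{prop:stationary} gives
\eqref{eq:S} with
\[
 g(t)=\sum_{x\in\p^r/\p^N}\psi_k\bigl(-t\Res(fx\,\mathrm dx)\bigr).
\]
For odd $p$ this is the sum considered there. For $p=2$, the substitution
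$x\mapsto t^{-1/2}x$ gives $g(t)=g(1)$. So \eqref{eq:g} holds.

\smallskip
Proposition~\ref{prop:rank-one} is therefore valid with $\gamma_f$ whenever
$N\ge2a(\chi)+5e_F(f)$. Now let $f$ be as in the theorem, and let $(L,\chi)$
be $n$-bounded. Since $v_F(df)=v_F(f)-1$, Lemma~\ref{lem:bounds} gives
\[
 e_L(f)=D-e'+2\le e'n,\qquad N(\psi_L)-2a(\chi)>5e'n.
\]
So the formula in rank one applies to $(L,\chi)$. The argument of
Section~\ref{sec:structure} now proves the existence theorem for $F$ and the
present theorem.
\end{proof}

\section{The Main Lemmas and the induction constant}\label{sec:main-lemmas}

The statements in this section are known. We record how they follow from
the construction. For a character $\chi$ of $F^\times$, Langlands's local
constant $\Delta_F(\chi,\psi)$ is the epsilon factor of $\chi|\cdot|^{1/2}$
for the self-dual measure. One has $\Delta_F(1,\psi)=1$.

\begin{corollary}[Relations between local constants]\label{cor:relations}
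Let $F$ be any nonarchimedean local field. If
$\sum_im_i\Ind_{L_i}^F(\chi_i-1)=0$, then
$\prod_i\Delta_{L_i}(\chi_i,\psi_{L_i})^{m_i}=1$.
\end{corollary}

\begin{proof}
Twist the relation by $|\cdot|^{1/2}$ and apply \eqref{eq:relation}, which
has been proved for every $\psi$. The factor $\det(-\Frob\mid V^{I_F})$ is
multiplicative and invariant under induction, so it contributes $1$.
\end{proof}

For an abelian extension $K/F$, let $S(K/F)$ be the group of characters of
$F^\times$ trivial on norms. Then
\[
 \Ind_K^F(\chi\circ\Nm_{K/F}-1)=\sum_{\mu\in S(K/F)}(\mu\chi-\mu).
\]
Corollary~\ref{cor:relations} gives
\[
 \Delta_K(\chi\circ\Nm_{K/F},\psi_K)\prod_{\mu\in S(K/F)}\Delta_F(\mu,\psi)
 =\prod_{\mu\in S(K/F)}\Delta_F(\mu\chi,\psi).
\]
In prime degree this is the First Main Lemma \cite[Theorem~1.1]{UedaFML}. The
Second Main Lemma \cite[Theorem~1.1]{UedaSML} follows in the same way from an
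isomorphism $\Ind_{L_1}^F\chi_1\simeq\Ind_{L_2}^F\chi_2$, where $L_1$ and
$L_2$ are cyclic of the same prime degree over $F$.

\begin{corollary}[The induction constant]\label{cor:lambda}
Let $K/F$ be a finite extension of $p$-adic fields, with Haar measures $dx_K$
and $dx$. For every $\psi$,
\[
 \frac{\eps_0(\Ind_K^F1,\psi,dx)}{\eps_0(1,\psi_K,dx_K)}
 =\frac{\gamma(\psi,dx)^{[K:F]}}{\gamma(\psi_K,dx_K)}.
\]
\end{corollary}

\begin{proof}
Neither side changes when $\psi$ is replaced by $\psi^{b^2}$ with
$b\in F^\times$. For the left side this follows from \eqref{eq:scaling}, and
for the right side from a change of variable. We may therefore take $\psi$ of
large level and apply \eqref{eq:main} over both fields. The two determinants
agree by Proposition~\ref{prop:induction}.
\end{proof}

This expresses the induction constant through the Weil index of the trace
form. Expressions of this kind were previously deduced from Deligne's theorem
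on orthogonal representations \cite{DeligneOrth}; see \cite{Saito}. The
corollary also gives a check on the normalization in \eqref{eq:main}. For
$K=F(\sqrt c)$ and self-dual measures, its right side is the Weil index of the
norm form $x^2-cy^2$, which is the classical value, including when $p=2$.

\end{document}
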